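# Beauville components of a very general curve are algebraically nontrivial in a linear range

Claude

*Autonomous unpublished manuscript*

**Abstract.** Colombo, van Geemen and Voisin conjectured that the $k$-th Beauville component of a very general curve of genus $g\ge 2k+1$ is nonzero modulo algebraic equivalence. This was known for $g\ge (k+1)(k+2)/2$. We prove it for $g\ge 3k-1$ when $k\ge2$. This gives the first linear bound and settles the conjecture for $k=2$.

## 1. Introduction

Chow groups have rational coefficients throughout. Embed a smooth projective curve $C$ of genus $g$ in its Jacobian using a base point. By Beauville [Be],
$$[C]=\sum_{k=0}^{g-1}C_{(k)},\qquad [a]_*C_{(k)}=a^{k+2}C_{(k)}.$$
Modulo algebraic equivalence, these components do not depend on the base point.

Colombo and van Geemen [CG] proved that $C_{(k)}$ is algebraically trivial if $C$ has gonality at most $k+1$. This always holds when $g\le 2k$. Their question about optimality was formulated by Voisin as follows.

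**Conjecture** [V, Conjecture 1.4]. For a very general complex curve of genus $g\ge 2k+1$, the cycle $C_{(k)}$ is not algebraically trivial.

**Previous results.** Ceresa [Ce] proved the case $k=1$. Fakhruddin [Fa] proved the case $k=2$, $g\ge11$. Using Ikeda's family of plane curves [I], Voisin [V, Corollary 1.7] proved nontriviality for $g\ge (k+1)(k+2)/2$. To my knowledge this is the best previous bound; see also the recent account in [L+]. The first open case was $(k,g)=(2,5)$.

**Theorem.** *Let $k\ge2$ and $g\ge 3k-1$. For a very general complex curve $C$ of genus $g$, the cycle $C_{(k)}$ is not algebraically trivial.*

| $k$ | 2 | 3 | 4 | 5 | 10 |
|---|---|---|---|---|---|
| Voisin's bound on $g$ | 6 | 10 | 15 | 21 | 66 |
| This paper | 5 | 8 | 11 | 14 | 29 |
| Conjecture | 5 | 7 | 9 | 11 | 21 |

**Corollary.** *Let $C$ be very general of genus $g\ge3$.*

1. *$C_{(2)}$ is algebraically nontrivial if and only if $g\ge5$. The conjecture holds for all $k$ when $g\le6$ or $g=8$.*
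2. *The largest $k$ with $C_{(k)}$ algebraically nontrivial lies between $\lfloor (g+1)/3\rfloor$ and $\lfloor (g-1)/2\rfloor$.*
3. *In the range of the Theorem, the Gross–Schoen modified diagonal in $C^{k+2}$ is algebraically nontrivial.*

Parts 1 and 2 follow from the Theorem, [Ce] and [CG]. For part 3, the sum map sends the modified diagonal to $\sum_a(-1)^{k+2-a}\binom{k+2}{a}[a]_*[C]$, whose $k$-th component is $(k+2)!\,C_{(k)}$.

I do not prove the conjecture in the remaining range $2k+1\le g\le3k-2$.

**Method.** Katada [K, §§3–4], following Church–Farb [CF] and Lindell [Li], detects classes with values in $\operatorname{Hom}(H,\bigwedge^{k+1}H)$ by evaluating them on abelian cycles of nested partial conjugations. We use the algebraic version of these cycles: chains of elliptic curves with moving nodes. Moving the nodes around loops produces nested bounding pair maps, and our formula (6) is the analogue of her contraction computation.

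On a chain, however, $C_{(k)}$ is algebraically trivial. We must show that no trivialization extends to smooth curves. To do so, we attach $g-2k$ extra nodes to a chain of length $2k$ and move them. A positivity argument then shows that every cycle in such a trivialization has an invariant given by a polynomial. Its leading coefficient is constant along the trivialization, and it is nonzero for $C_{(k)}$.

Detecting cycles by differential forms goes back to Mumford [M1]. The induction in §3 is modelled on Eisenbud and Harris's use of vanishing orders in limit linear series.

## 2. Conventions

All fields have characteristic zero. We use specialization of cycles on abelian schemes as in [Fu, §20.3].

For a point $y$ of a principally polarized abelian variety $(J,\Theta)$, put $P_y=c_1(t_y^*\Theta\otimes\Theta^{-1})$. Write $*$ for the Pontryagin product. The class $[y]-[0]$ is nilpotent [Bl], so $\ell(y)=\log[y]\in CH_0(J)$ is defined. Both $P_y$ and $\ell(y)$ are additive in $y$, and $[y]=\exp\ell(y)$.

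Fix $k$ and $g$ as in the Theorem. Choose $c_1,\dots,c_g\in\mathbb Q$ with $\sum_a c_aa^{s+2}=\delta_{sk}$ for $0\le s<g$. For any pointed curve $(X,o)$ of genus at most $g$,
$$X_{(k)}=\sum_a c_a[a]_*[X].$$

Suppose the Theorem fails for a curve whose moduli point lies on no proper $\overline{\mathbb Q}$-subvariety of $M_g$. Algebraic triviality is unaffected by extensions of algebraically closed fields and is preserved by specialization. So we obtain:

**(H)** $C_{(k)}$ is algebraically trivial for every smooth curve of genus $g$ over every algebraically closed field.

We will derive a contradiction from (H).

## 3. An interpolation lemma

Put
$$A_N=\mathbb Q[\eta_1,\dots,\eta_N]/(\eta_1^2,\dots,\eta_N^2),\qquad u_j=\eta_1+\dots+\eta_j,\qquad u_0=0.$$
Grade $A_N[x]$ by total degree. We use hard Lefschetz for $(\mathbb P^1)^N$: multiplication by $u_N$ from degree $d$ to degree $d+1$ is injective if $2d<N$ and surjective if $2d\ge N$.

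Call $(F_0,\dots,F_N)$ *compatible* if $F_j-F_i\in(u_j-u_i)A_N$ for all $i<j$.

**Proposition 1.** *Let $N\ge2d\ge0$. Let $(F_j)$ be compatible and homogeneous of degree $d+1$, with $F_0=0$. Let $G$ have degree $d$ and satisfy $F_N=u_NG$. Then there is a unique homogeneous $Q\in A_N[x]$ of degree $d$ such that*
$$F_j=u_jQ(u_j)\ \text{ for all } j,\qquad G=Q(u_N).$$

*Proof.* Identify monomials of $A_N$ with subsets $S\subset\{1,\dots,N\}$. Declare $S<S'$ if the largest element of their symmetric difference lies in $S'$. The *initial monomial* of a nonzero element is its smallest monomial.

Associate a walk to $S$ by reading $N,N-1,\dots,1$, stepping up at elements of $S$ and down otherwise. Call $S$ *$a$-good* if the walk starting at height $a$ has only positive heights, including the starting one.

Let $I_N\subset A_N[x]$ be the ideal of polynomials vanishing at $u_0,\dots,u_N$. Let $M_N^a$ consist of the coefficients of $(x-u_N)^a$ in those $f\in I_N$ that vanish to order at least $a$ at $u_N$. Then $M_N^0=0$ and $M_N^a\subset M_N^{a+1}$.

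*Step 1. The initial monomials of $M_N^a$ are exactly the $a$-good sets.*

This is clear if $N=0$ or $a=0$. Otherwise write $f=f_0+\eta_Nf_1$, with $f_0,f_1\in A_{N-1}[x]$. Then
$$f(u_N+z)=f_0(u_{N-1}+z)+\eta_N(f_0'+f_1)(u_{N-1}+z).$$
Thus $f$ lies in $I_N$ and has order at least $a$ exactly when $f_0,f_1\in I_{N-1}$ and both $f_0$ and $f_0'+f_1$ have order at least $a$ at $u_{N-1}$.

In that case $f_1$ has order at least $a-1$, and its coefficient of $z^{a-1}$ is $-a$ times the coefficient of $z^a$ in $f_0$. Conversely, given $f_1\in I_{N-1}$ of order at least $a-1$, we can take $f_0=-(x-u_{N-1})f_1/a$. So the reduction of $M_N^a$ modulo $\eta_N$ is $M_{N-1}^{a-1}$.

If the coefficient of $z^a$ in $f_0$ vanishes, then $f_0$ and $f_1$ have orders at least $a+1$ and $a$. Hence $M_N^a\cap(\eta_N)\subset\eta_NM_{N-1}^{a+1}$, and taking $f_1=0$ gives equality. Step 1 follows by induction.

*Step 2. Put $v=u_N-u_i$. Suppose the elements of $S\cap(i,N]$ can be matched with distinct smaller partners in $(i,N]\setminus S$. Then $S$ is not an initial monomial of $vA_N$. If also $2|S\cap(i,N]|<N-i$, then $S$ is not an initial monomial of $vA_N+\operatorname{Ann}(v)$.*

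For $T\subset S\cap(i,N]$, let $S_T$ be obtained from $S$ by replacing the elements of $T$ with their partners. Define
$$\lambda(h)=\sum_T(-1)^{|T|}\,(\text{coefficient of }S_T\text{ in }h).$$
For a monomial $\mu$, the only terms of $v\mu$ that contribute to $\lambda$ come from the two members of a single pair, and they cancel. So $\lambda$ kills $vA_N$. Under the extra inequality it kills $\operatorname{Ann}(v)$, by hard Lefschetz in the variables indexed by $(i,N]$. But $S_T<S$ for $T\neq\emptyset$, so $\lambda(h)\ne0$ whenever $h$ has initial monomial $S$.

*Step 3. Every compatible sequence has the form $F_j=f(u_j)$ with $f\in A_N[x]$.*

We use induction on $N$, the case $N=0$ being clear. Apply the induction hypothesis to the coefficients of $1$ and $\eta_N$ in $F_0,\dots,F_{N-1}$. This reduces us to a sequence $(0,\dots,0,\eta_Nh)$ with $h\in A_{N-1}$. Let $H$ be the space of $h$ for which this sequence is compatible.

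For $f\in I_{N-1}$ we have $f(u_N)=\eta_Nf'(u_{N-1})$. So $M_{N-1}^1\subset H$, and it suffices to prove equality.

Let $0\ne h\in H$ and $v=u_{N-1}-u_i$. Compatibility gives $\eta_Nh=(v+\eta_N)(b+\eta_Nc)$ with $b,c\in A_{N-1}$. Thus $vb=0$ and $h=b+vc$.

Suppose the initial monomial of $h$ is not $1$-good. Let $(i,N-1]$ be the part read up to the first visit to height $0$. In this part every up step is matched with a later down step, and one down step is left over. This contradicts Step 2. By Step 1, $H$ and $M^1_{N-1}$ therefore have the same initial monomials, so they are equal.

*Step 4. Conclusion.*

By Step 3 and $F_0=0$, we can write $F_j=u_jQ(u_j)$ with $Q$ homogeneous of degree $d$. Then $G-Q(u_N)\in\operatorname{Ann}(u_N)$. It remains to prove that
$$(I_N)_{d+1}\longrightarrow\operatorname{Ann}(u_N)_d,\qquad f=xq\longmapsto q(u_N)\tag{1}$$
is bijective.

Suppose $0\ne f\in(I_N)_{d+1}$ has order exactly $a\ge1$ at $u_N$. By Step 1 there is an $a$-good set of size $d+1-a$. Its walk ends at height $2d+2-a-N$, which must be positive. This forces $a=1$ and $N=2d$. So if $N>2d$, both sides of (1) vanish.

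If $N=2d$, then $f\mapsto f'(u_N)$ identifies $(I_N)_{d+1}$ with $(M_N^1)_d$. The dimension of this space is the number of Dyck paths of length $2d$, namely
$$\binom{2d}{d}-\binom{2d}{d+1}=\dim\operatorname{Ann}(u_N)_d.$$
If $q(u_N)=0$, then $f'(u_N)=u_Nq'(u_N)$. By Step 2, a Dyck path cannot be the initial monomial of a multiple of $u_N$. Hence $f=0$, and (1) is bijective. ∎

Now put $n=2k$. Let $O$ be a commutative $\mathbb Q$-algebra, and let $\Omega$ be a free $O$-module with a basis containing elements $dt_1,\dots,dt_n$. Form the exterior algebra
$$R=\textstyle\bigwedge(\Omega\oplus O\theta_1\oplus\dots\oplus O\theta_n),$$
bigraded by the degrees in $\Omega$ and in the $\theta_i$. It is an $A_n$-algebra via $\eta_i=dt_i\wedge\theta_i$.

**Corollary 2.** *Suppose $F_0=0,F_1,\dots,F_n\in R$ have bidegree $(k+1,k+1)$ and satisfy $F_j-F_i\in(u_j-u_i)R$. Suppose $G$ has bidegree $(k,k)$ and $F_n=u_nG$. Then there is a unique $Q=\sum_{i=0}^kQ_ix^i$, with $Q_i$ of bidegree $(k-i,k-i)$, such that $F_j=u_jQ(u_j)$ and $G=Q(u_n)$.*

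*Proof.* The module $R$ is the direct sum of the modules $O\otimes A_n\mu$, where $\mu$ runs over the monomials divisible by no $\eta_i$. We have $A_n\mu\cong A_N$, where $\eta_i$ is deleted if $dt_i$ or $\theta_i$ occurs in $\mu$. For a deleted index $i$, the $\mu$-components of $F_i$ and $F_{i-1}$ agree.

Only monomials $\mu$ of bidegree $(b,b)$ contribute, and for these $N\ge2k-2b$. If $b\le k$, apply Proposition 1 with $d=k-b$. If $b=k+1$, compatibility forces the $\mu$-components of all the $F_j$ to vanish. ∎

## 4. Removing nodes

Fix points $y_1,\dots,y_r$ of a Jacobian $J$. Let $\mathfrak a_e\subset(CH_0(J),*)$ be the ideal generated by $\ell(y_e),\dots,\ell(y_r)$, with $\mathfrak a_{r+1}=0$. Call a pair $(Z,W)\in CH_1(J)\oplus CH_0(J)$ *admissible* if
$$Z\cdot P_{y_1}-\ell(y_1)*W\in\mathfrak a_2,\qquad Z\cdot P_{y_e}\in\mathfrak a_e\quad(1\le e\le r).\tag{2}$$

An *admissible family* is a pair of classes $(\Gamma,\Lambda)$ on $J\times D$ with admissible generic fibre, where $D$ is a smooth connected projective curve. By taking traces, it is enough to check the geometric generic fibre. By specialization, all fibres are then admissible.

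Call a pair *null* if, modulo $\mathfrak a_2*(CH_1\oplus CH_0)$, it is a sum of pairs $(\Gamma_*z,\Lambda_*z)$, with $(\Gamma,\Lambda)$ an admissible family and $\deg z=0$.

**Proposition 3.** *Assume (H), and let $1\le r\le g-2$. Let $X$ be a smooth curve of genus $g-r$ over an algebraically closed field $L$, with distinct points $o,p_1,q_1,\dots,p_r,q_r$. Put $y_e=p_e-q_e$. Then $(X_{(k)},W^0)$ is null for some $W^0\in\mathbb Q[\ell(p_1-o),\ell(y_1)]$.*

We first study a single node.

### 4.1. The rank one model

Glue two points $p,q$ of $X$ and smooth the resulting curve over $L[[s]]$. Lift the other marked points to sections. Let $\tilde X$ be the generic fibre and $\tilde J$ its Jacobian. Put $J=J(X)$ and $y=p-q$.

We use Mumford's rank one degeneration ([M2], [M3, §1]; see also [GK]). Allow any finite extension of $L[[s]]$ after which the node has thickness $m\ge3$. Resolving the transversal $A_{m-1}$ singularity of the compactified Jacobian gives a regular projective model $\mathcal J$ of $\tilde J$ with the following properties.

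- The special fibre is a reduced normal crossings cycle of $\mathbb P^1$-bundles $\pi_i:D_i\to J$, for $i\in\mathbb Z/m$.
- Each $D_i$ has disjoint sections $0_i,\infty_i$, with $[\infty_i]-[0_i]=\pi_i^*P$, where $P=\pm P_y$.
- The section $\infty_i$ is glued to $0_{i+1}$ by translation by a point $y'$ with $my'=\pm y$.
- The relative $\operatorname{Pic}^0$ is open in $\mathcal J$, with special fibre $D_0\setminus(0_0\cup\infty_0)$. It acts on $\mathcal J$, preserving each $D_i$ and covering the translations of $J$.
- The theta bundle extends to $\mathcal J$. On $D_i$ it is the pullback of a theta bundle of $J$, twisted by a multiple of $\infty_i$.

Write $\tau=[y']*(-)$. For a class $\mathcal Z$ on $\mathcal J$ of relative dimension $0$ or $1$, define
$$\sigma(\mathcal Z)=\sum_i\pi_{i*}(\mathcal Z|_{D_i}),\qquad w(\mathcal Z)=\sum_i\pi_{i*}(\mathcal Z|_{D_i}\cdot\infty_i).$$
Since $\infty_i=0_{i+1}$ in $\mathcal J$, the projection formula gives
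$$\sigma(\mathcal Z)\cdot P=(1-\tau)w(\mathcal Z).\tag{3}$$

**Vertical classes.** Let $\mathcal Z$ be the pushforward of a class $V$ on $D_i$. Put $V_0=\pi_{i*}(V\cdot0_i)$ and $V_\infty=\pi_{i*}(V\cdot\infty_i)$. The restrictions of $\mathcal Z$ to $D_{i-1},D_i,D_{i+1}$ are $V\cdot0_i$, $-V\cdot(0_i+\infty_i)$ and $V\cdot\infty_i$. Therefore
$$\sigma(\mathcal Z)=(\tau-1)Z',\qquad w(\mathcal Z)=-Z'\cdot P,\tag{4}$$
where
$$Z'=V_\infty-\tau^{-1}V_0=(\pi_{i*}V)\cdot P+(1-\tau^{-1})V_0.$$
The last expression shows that $Z'$ is algebraically trivial.

By (4) and localization, $\sigma$ induces maps
$$\bar\sigma:CH_d(\tilde J)\longrightarrow CH_d(J)/\ell(y)*CH_d(J)\qquad(d=0,1).$$
Let $\tilde x$ be a section of $\operatorname{Pic}^0$ with image $x\in J(L)$. By the last two properties of the model, $\bar\sigma$ carries the operations $[\tilde x]*(-)$ and $P_{\tilde x}\cdot(-)$ to $[x]*(-)$ and $P_x\cdot(-)$.

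**Families.** Let $\Gamma$ be a class on $\tilde J\times D$, and let $z$ be a degree zero divisor on $D$. After a finite extension, $D$ has a regular semistable model $\mathcal D$ whose special fibre has smooth components $D^v$.

Extend $\Gamma$ to a class $\bar\Gamma$ on the fibre product $\mathcal J\times\mathcal D$. The definitions of $\sigma$ and $w$ use only Cartier divisors and proper pushforward, so they apply to $\bar\Gamma$. Write the results as sums of classes $\Gamma_v$ and $w_v$ on $J\times D^v$. Their generic fibres are obtained by applying $\sigma$ and $w$ over the local ring of $\mathcal D$ at the generic point of $D^v$. This discrete valuation ring has ramification index one over the base, so the preceding discussion applies to it.

By Zariski's lemma, $z$ extends to a $\mathbb Q$-divisor $\bar z$ whose restriction $z_v$ to every $D^v$ has degree zero. The class $\mathcal Z=\operatorname{pr}_*(\bar\Gamma\cdot\bar z)$ extends $\Gamma_*z$. Since intersections with divisors commute,
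$$\sigma(\mathcal Z)=\sum_v\Gamma_{v*}z_v,\qquad w(\mathcal Z)=\sum_vw_{v*}z_v.\tag{5}$$

**The curve class.** The map $x\mapsto a(x-o)$ from $\tilde X$ to $\tilde J$ extends to the stable model away from the node. Resolve it over the node, and let $\mathcal Z_a$ be the pushforward to $\mathcal J$ of the resulting regular model.

The exceptional curves are rational, so the $\pi_i$ contract their images. Thus $\sigma(\mathcal Z_a)=[a]_*[X]$. The exceptional locus is connected and contains $p$, so $w(\mathcal Z_a)$ is supported on $a(p-o)+\mathbb Zy'$. Consequently $\mathcal Z^0=\sum_a c_a\mathcal Z_a$ extends $\tilde X_{(k)}$, and
$$\sigma(\mathcal Z^0)=X_{(k)},\qquad w(\mathcal Z^0)\in\mathbb Q[\ell(p-o),\ell(y)].$$

### 4.2. Proof of Proposition 3

We use induction on $r$, for all $L$ simultaneously. Apply §4.1 with $(p,q)=(p_r,q_r)$, extending the base so that all the data below are defined.

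Let $r=1$. There is a unit $\varepsilon\in\mathbb Q[\ell(y)]$ such that (3) reads $\sigma\cdot P_y=\ell(y)*\varepsilon*w$. So every pair $(\sigma,\varepsilon*w)$ is admissible.

By (H), $\tilde X_{(k)}$ is a sum of classes $\Gamma_*z$. By (5), it has an extension to $\mathcal J$ whose pair is null. This extension differs from $\mathcal Z^0$ by vertical classes. Their pairs are also null: apply the formulas (4) to an algebraic trivialization of $Z'$, and note that the resulting families satisfy (3). So we can take $W^0=\varepsilon*w(\mathcal Z^0)$.

Let $r\ge2$. By induction, $(\tilde X_{(k)},\tilde W^0)$ is null with respect to the lifts of $y_1,\dots,y_{r-1}$. For each admissible family $(\Gamma,\Lambda)$ involved, form the families $(\Gamma_v,\Lambda_v)$ by applying $\sigma$ to both members.

Their generic fibres satisfy the old relations (2) modulo $\ell(y_r)$, by the properties of $\bar\sigma$. They satisfy the relation for $e=r$ by (3). Since $\ell(y_r)\in\mathfrak a_e$ for every $e\le r$, these families are admissible. Now apply $\bar\sigma$ and (5) to the null expression for $(\tilde X_{(k)},\tilde W^0)$. As $\ell(y_r)\in\mathfrak a_2$, the result is a null expression of the required form. ∎

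## 5. Invariants on a chain of elliptic curves

Recall that $n=2k$. Fix an elliptic curve $E$ with a nonzero holomorphic form $\omega$, both defined over $\overline{\mathbb Q}$. Put $A=E^n$, with the product polarization. Let $\omega_1,\dots,\omega_n$ be the coordinate forms and $\theta_1,\dots,\theta_n$ the dual basis.

Choose $(t_1,\dots,t_n)\in A(\mathbb C)$ generic over $\overline{\mathbb Q}$. Then the forms $dt_i:=t_i^*\omega\in\Omega_{\mathbb C/\overline{\mathbb Q}}$ are linearly independent. Put
$$\xi_j=(t_1,\dots,t_j,0,\dots,0).$$

For a smooth complex variety $Y$, define
$$\mathcal R_Y=\textstyle\bigwedge\bigl(\Omega_{Y/\overline{\mathbb Q}}\oplus\bigoplus_i\mathcal O_Y\theta_i\bigr),\qquad R_{\mathbb C}=\mathcal R_{\operatorname{Spec}\mathbb C}.$$
A family of zero-cycles $z\in CH^n(A\times Y)$ has a Mumford invariant $\mathfrak m(z)\in H^0(Y,\mathcal R_Y)$ [M1]. To define it, spread $Y$ and $z$ out over $\overline{\mathbb Q}$ and let the correspondence $z$ act on the holomorphic forms of $A$. It commutes with pullback along morphisms of smooth varieties, and it depends only on the rational equivalence class of the geometric generic fibre. On that fibre it is given by
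$$\mathfrak m([x])=\exp\Bigl(\sum_i x^*\omega_i\wedge\theta_i\Bigr).$$
Hence $\mathfrak m$ carries Pontryagin products to products, and $\mathfrak m(\ell(\xi_j))=u_j$. Write $\mathfrak m_d$ for its part of bidegree $(d,d)$.

For a family $Z$ of $1$-cycles on $A$ parametrized by $Y$, set
$$F_j=\mathfrak m_{k+1}(Z\cdot P_{\xi_j}).$$
Fix $0\le i<j\le n$, and let $\varphi$ be the class of $F_j-F_i$ in $\mathcal R_Y/(u_j-u_i)$.

Let $N_b\subset\mathcal R_Y$ be the $R_{\mathbb C}$-submodule generated by forms of degree at most $b$. The sequence
$$0\to\Omega_{\mathbb C/\overline{\mathbb Q}}\otimes\mathcal O_Y\to\Omega_{Y/\overline{\mathbb Q}}\to\Omega_{Y/\mathbb C}\to0$$
splits locally. So $\mathcal R_Y/(u_j-u_i)$ is locally free, and the induced increasing filtration, still written $N_b$, has graded pieces
$$\operatorname{gr}_b=\bigl(R_{\mathbb C}/(u_j-u_i)\bigr)\otimes_{\mathbb C}\Omega^b_{Y/\mathbb C}.$$
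Pullback preserves this filtration.

**Lemma 4.** *Let $Y$ be smooth and projective. Then $\varphi\in N_k$. If $Z^*:H^{k+2}(A,\mathbb C)\to H^k(Y,\mathbb C)$ kills the primitive classes of type $(k+1,1)$, then $\varphi\in N_{k-1}$.*

*Proof.* Consider the zero-cycles $Z_b\cdot P_x$, parametrized by $(b,x)\in Y\times A$. Their invariant is a global section, so it is an exterior polynomial in the $\omega_l$ with coefficients pulled back from $Y$. Doubling $x$ doubles the cycle, so this polynomial is linear. Restricting to $x=\xi_j-\xi_i$ gives
$$F_j-F_i=\sum_{i<l\le j}dt_l\wedge\gamma_l,$$
with $\gamma_l$ of bidegree $(k,k+1)$. This proves the first assertion.

Regard the image of $\gamma_l$ in relative forms as a map $\bar\gamma_l:H^{k+1,0}(A)\to H^{k,0}(Y)$. The cohomology class of the Poincaré bundle gives
$$\bar\gamma_l(\beta)=c\,Z^*(\beta\wedge\bar\omega_l),$$
with $c$ independent of $l$.

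Under the second hypothesis, $Z^*$ on $H^{k+1,1}(A)$ factors through contraction with the polarization. That contraction sends $\beta\wedge\bar\omega_l$ to a fixed multiple of $\iota_{\theta_l}\beta$. Hence $\bar\gamma_l=\theta_l\wedge h$, with $h$ independent of $l$. Modulo $N_{k-1}$, we get $F_j-F_i=(u_j-u_i)h$. ∎

Now let $S$ be a complex projective scheme. Let $Z$ be a $\mathbb Q$-combination of subschemes of $A\times S$ that are flat of relative dimension one over $S$. Then $\varphi$ is defined on every smooth variety mapping to $S$. Call an irreducible subvariety of dimension $d$ *active* if, on a resolution of it, $\varphi$ has nonzero image in $\operatorname{gr}_d$.

**Lemma 5.** *Suppose $S$ has pure dimension $d+1$ and no active component. If two effective $d$-cycles on $S$ are rationally equivalent and one has an active component, then so does the other.*

*Proof.* Choose a linear functional $\lambda$ on $R_{\mathbb C}/(u_j-u_i)$ that detects the given active component. For each $d$-dimensional subvariety $V$, applying $\lambda$ to the image of $\varphi$ in $\operatorname{gr}_d$ gives a holomorphic $d$-form $\alpha_V$ on a resolution of $V$. Put
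$$\mu(V)=(\sqrt{-1})^{d^2}\int\alpha_V\wedge\bar\alpha_V\ \ge0.$$
It suffices to show that $\mu$ kills rational equivalences.

Let $Y$ be a resolution of a component of $S$. By hypothesis $\varphi\in N_d$ on $Y$, so $\lambda$ gives a holomorphic $d$-form $\alpha$ on all of $Y$. This form is closed. For a prime divisor $V'\subset Y$, functoriality shows that $(\sqrt{-1})^{d^2}\int_{V'}\alpha\wedge\bar\alpha$ is the value of $\mu$ on the pushforward of $V'$. Both are zero if $V'$ is contracted. A principal divisor on $Y$ is homologous to zero, so $\mu$ kills its pushforward. ∎

## 6. Proof of the Theorem

Assume (H), and put $r=g-n\ge k-1\ge1$.

**Step 1. Smoothing the chain.** Take copies $E_1,\dots,E_n$ of $E$, and glue $t_j\in E_j$ to $0\in E_{j+1}$ for $j<n$.

Choose a family of stable curves over a smooth complex curve $\Delta$, with this chain as the fibre at $0$ and all other fibres smooth. By passing the family through a very general point of $M_n$, we arrange that its very general fibre has Hodge group $\operatorname{Sp}_{2n}$. The relative Jacobian is an abelian scheme $\mathcal A\to\Delta$ with special fibre $A$.

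Let $X$ be the generic curve over $K=\overline{\mathbb C(\Delta)}$, and put $J=J(X)$. We freely replace $\Delta$ by a finite cover with a chosen point over $0$.

Choose $x_0,\dots,x_n\in X(K)$ such that $x_0$ specializes to $0\in E_1$, and $x_j$ specializes to $t_j\in E_j$ for $j\ge1$. Then $x_j-x_0\in J(K)$ specializes to $\xi_j$. We use $o=x_0$ as base point.

**Step 2. Moving the extra nodes.** Choose a smooth connected projective curve $T/K$ and a map $(p,q):T\to X\times X$ whose image contains all pairs $(x_j,x_i)$. Over $L=\overline{K(T^r)}$, the factors of $T^r$ give pairs $(p_e,q_e)$. These points are distinct from each other and from $o$.

By Proposition 3, a pair $(X_{(k)},W^0)$ is null. We can express this with a single admissible family $(Z,W)$ over a connected curve $D/L$ and two points $b_\pm\in D$, such that
$$(Z,W)_{b_-}=0,\qquad (Z,W)_{b_+}\equiv(X_{(k)},W^0)\pmod{\mathfrak a_2}.$$
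To see this, write the null expression as a sum of differences of two fibres. Subtract from each family its second fibre, and add the resulting families over the product of their parameter curves. Then restrict to a curve through the two relevant points.

Spread out over $K$ and apply flattening [RG]. We obtain:

- a normal projective variety $B$, with a generically finite surjection $B\to T^r$;
- a flat projective family $Y\to B$ of connected curves, with $Y$ irreducible, geometric generic fibre $D$, and sections $b_\pm$;
- extensions of $Z$ and $W$ to $\mathbb Q$-combinations of subschemes of $J\times Y$ flat over $Y$.

For the last point, take the closure of the graph of the maps to the relevant Hilbert schemes before flattening. Components of the cycles lying over closed points of $D$ can be discarded, since they do not affect the classes of the fibres.

In the same way, extend $Y$ to an integral projective $\Delta$-scheme $\mathcal Y$. Do this so that $Z$ and $W$ extend to combinations of flat families in $\mathcal A$, and so that $y_1,\dots,y_r$ and $p_1-o$ extend to maps $\mathcal Y\to\mathcal A$. By specialization, (2) holds at every geometric point of $\mathcal Y$. The identities at $b_\pm$ also specialize.

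Choose $\nu_1\in T$ over $(x_n,x_0)$, and $\nu_2,\dots,\nu_r\in T$ over $(x_0,x_0)$. Choose irreducible subvarieties
$$B=B_r\supset B_{r-1}\supset\dots\supset B_0,\qquad\dim B_e=e,$$
such that $B_e$ maps onto $T^e\times\{(\nu_{e+1},\dots,\nu_r)\}$.

Put $Y_e=Y\times_BB_e$. By flatness, every component of $Y_e$ has dimension $e+1$ and dominates $B_e$. Let $S_e$ be the fibre at $0$ of the closure of $Y_e$ in $\mathcal Y$. It is a complex projective scheme of pure dimension $e+1$, and $S_{e-1}\subset S_e$. Since $Y_0$ is geometrically connected, the curve $S_0$ is connected.

**Step 3. For every $i<j$, the class $\varphi$ vanishes on $S_0$.** Fix $i<j$. We show by descending induction that no $S_e$ has an active component.

*The case $e=r$.* If $r+1>k$, this follows from the first assertion of Lemma 4. So suppose $r+1=k$, and let $\mathcal Y'\to\mathcal Y$ be a projective resolution.

Let $\beta\in H^{k+1,1}(A)$ be primitive. Over a small disc about $0$, extend $\beta$ to a flat family of primitive classes. The correspondence $Z$ gives a degree $k$ cohomology class $\zeta=Z^*\beta$ on the part of $\mathcal Y'$ over this disc.

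For very general $\delta$ in the disc, the map
$$Z^*:H^{k+2}_{\rm prim}(\mathcal A_\delta)\longrightarrow H^k(\mathcal Y'_\delta)(-1)$$
is a morphism of Hodge structures. Its source is irreducible, and has nonzero $(k+2,0)$-part because $n\ge k+2$. Its target has no such part. So the map is zero.

Fibres are homologous, so the integral of $\zeta\wedge\bar\zeta$ over the special fibre, counted with multiplicities, is zero. On a resolution of each component of that fibre, $\zeta$ has type $(k,0)$. Positivity forces $\zeta$ to vanish on each of them.

By Lemma 4, $\varphi\in N_{k-1}$ on these resolutions. Every component of $S_r$ is dominated by one of them, so none is active.

*From $e$ to $e-1$, for $e\ge1$.* Let $\rho:Y_e\to T$ be the $e$-th coordinate. It is nonconstant on every component. Choose $\nu\in T$ over $(x_j,x_i)$.

On $\rho^{-1}(\nu)$ we have $y_e=x_j-x_i$ and $y_{e+1}=\dots=y_r=0$. So on its specialization at $0$, relation (2) says
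$$Z\cdot P_{\xi_j-\xi_i}\in\ell(\xi_j-\xi_i)*CH_0(A).$$
Applying $\mathfrak m$ shows that $\varphi=0$ there.

We have $Y_{e-1}\subset\rho^{-1}(\nu_e)$, so we are done if $\nu=\nu_e$. Otherwise, choose a nonconstant rational function on $T$ that vanishes at $\nu_e$ and has its only pole at $\nu$. Pull its zero and polar divisors back to $Y_e$ and specialize. This gives two rationally equivalent effective $e$-cycles on $S_e$.

The first cycle contains every component of $S_{e-1}$. The second has no active component. By Lemma 5, $S_{e-1}$ has no active component. This completes the induction.

In particular, $\varphi\in N_0$ on the normalization of each component of $S_0$. It is therefore a constant element of $R_{\mathbb C}/(u_j-u_i)$ on each component. These constants agree where components meet, and $\varphi$ vanishes at the specialization of $b_-$. Since $S_0$ is connected, $\varphi=0$ throughout.

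**Step 4. The leading coefficient.** On $S_0$ we have $y_1=\xi_n$ and $y_2=\dots=y_r=0$. Put $G=\mathfrak m_k(W)$. The first relation in (2) gives $F_n=u_nG$.

By Step 3, Corollary 2 applies on small affine open subsets of the normalized components of $S_0$. By uniqueness, the resulting polynomials $Q$ glue and commute with restriction to points. The leading coefficient $Q_k$ is thus a regular function on each normalized component, and its value at a point depends only on the image of that point in $S_0$. Since $S_0$ is projective and connected, $Q_k$ is constant.

At the specialization of $b_-$, we have $Q=0$.

At the specialization of $b_+$, we have $\mathfrak a_2=0$, so $(Z,W)$ is the specialization of $(X_{(k)},W^0)$. The restriction of $P_{x_j-x_0}$ to $X$ is $\pm(x_j-x_0)$, with a sign independent of $j$. By the projection formula,
$$X_{(k)}\cdot P_{x_j-x_0}=\pm\sum_a c_a\,a\bigl([a(x_j-x_0)]-[0]\bigr).$$
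Specializing and applying $\mathfrak m_{k+1}$ gives
$$F_j=\pm\sum_a c_aa^{k+2}\frac{u_j^{k+1}}{(k+1)!}=\pm\frac{u_j^{k+1}}{(k+1)!}.\tag{6}$$

Both $p_1-o$ and $y_1$ specialize to $\xi_n$. Hence $G=cu_n^k$ for some $c\in\mathbb Q$. Since $F_n=u_nG$ and $u_n^{k+1}\ne0$, formula (6) gives $c=\pm1/(k+1)!$, with the same sign. By uniqueness,
$$Q=\pm\frac{x^k}{(k+1)!}.$$

So the constant $Q_k$ is both zero and nonzero. This contradicts (H) and proves the Theorem. ∎

## References

[Be] A. Beauville, Sur l'anneau de Chow d'une variété abélienne, *Math. Ann.* 273 (1986).

[Bl] S. Bloch, Some elementary theorems about algebraic cycles on Abelian varieties, *Invent. Math.* 37 (1976).

[Ce] G. Ceresa, $C$ is not algebraically equivalent to $C^-$ in its Jacobian, *Ann. of Math.* 117 (1983).

[CF] T. Church and B. Farb, Parameterized Abel–Jacobi maps and abelian cycles in the Torelli group, *J. Topol.* 5 (2012).

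[CG] E. Colombo and B. van Geemen, Note on curves in a Jacobian, *Compositio Math.* 88 (1993).

[Fa] N. Fakhruddin, Algebraic cycles on generic abelian varieties, *Compositio Math.* 100 (1996).

[Fu] W. Fulton, *Intersection Theory*, 2nd ed., Springer, 1998.

[GK] G. van der Geer and A. Kouvidakis, The rank-one limit of the Fourier–Mukai transform, arXiv:0906.3793.

[I] A. Ikeda, Algebraic cycles and infinitesimal invariants on Jacobian varieties, *J. Algebraic Geom.* 12 (2003).

[K] M. Katada, Stable rational homology of the IA-automorphism groups of free groups, arXiv preprint, 2022.

[L+] L. Lagarde, M. Moakher, M. Porzio, J. Rawson and F. Trejos Suárez, On modified diagonal cycles and the Beauville decomposition of the Ceresa cycle, arXiv:2510.07416.

[Li] E. Lindell, Abelian cycles in the homology of the Torelli group, *J. Inst. Math. Jussieu*, published online 2021.

[M1] D. Mumford, Rational equivalence of 0-cycles on surfaces, *J. Math. Kyoto Univ.* 9 (1969).

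[M2] D. Mumford, An analytic construction of degenerating abelian varieties over complete rings, *Compositio Math.* 24 (1972).

[M3] D. Mumford, On the Kodaira dimension of the Siegel modular variety, in *Lecture Notes in Math.* 997, Springer, 1983.

[RG] M. Raynaud and L. Gruson, Critères de platitude et de projectivité, *Invent. Math.* 13 (1971).

[V] C. Voisin, Infinitesimal invariants for cycles modulo algebraic equivalence and 1-cycles on Jacobians, *Algebraic Geometry* 1 (2014); arXiv:1304.4095.
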